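\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\LP{\mathrm{LP}}
\def\C{{\bf C}}
\def\R{{\bf R}}
\def\NN{{\mathcal N}}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\sect}[1]{\par\vspace{.25in}\noindent{\bf #1}\par\nopagebreak\vspace{.1in}}
\newcommand{\stat}[2]{\par\vspace{.1in}\noindent{\bf #1.} {\em #2}\par\vspace{.1in}}

\title{A sharp lower bound for the number of non-real zeros
of derivatives of real entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $f$ be the product of a real polynomial and an entire function of the
class $U_{2p}$. We prove that $f^{(n)}$ has at least $2p\lfloor n/2\rfloor$
non-real zeros. This is best possible for all $n$ and $p$, and it contains
the conjectures of Wiman and P\'olya for functions of finite order.
For fixed $f$ and large $n$ we show that a sector of opening $\theta$ in the
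upper half-plane contains $(p\theta/\pi+O(1))n$ zeros of $f^{(n)}$, with an
absolute implied constant. The tools are the argument principle for a
non-analytic transform of $f^{(n)}$ and the saddle point method.
\end{abstract}

\sect{1. Introduction}

An entire function is said to be real if its Taylor coefficients at $0$ are
real. We write $N(f)$ for the number of non-real zeros of $f$, counted with
multiplicity. For a real polynomial, Rolle's theorem gives $N(f')\le N(f)$.
It has been known since Laguerre that this can fail for transcendental
functions, and that the extent of the failure depends on the genus.

The appropriate classification is the following. For an integer $p\ge0$, let
$V_{2p}$ consist of the functions $e^{az^{2p+2}}w(z)$, where $a\le 0$ and $w$
is real entire, has only real zeros, and has genus at most $2p+1$. Put
$U_0=V_0$ and $U_{2p}=V_{2p}\setminus V_{2p-2}$. The class $U_0$ is the
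Laguerre--P\'olya class $\LP$. Let $U_{2p}^*$ be the set of products $Ph$,
where $P\not\equiv0$ is a real polynomial and $h\in U_{2p}$. Every real entire
function of finite order with $N(f)<\infty$ lies in exactly one class
$U_{2p}^*$, and its order $\rho$ satisfies $2p\le\rho\le 2p+2$.

If $f\in U_0^*$ is transcendental, then $N(f^{(n)})=0$ for large $n$, by the
work of Craven, Csordas and Smith \cite{CCS} and Kim \cite{Kim}. For $p\ge1$
there were two classical conjectures. Wiman predicted in 1911 that
$N(f'')\ge 2p$ for $f\in U_{2p}$, and P\'olya \cite{Pol} predicted in 1943
that $N(f^{(n)})\to\infty$ when $\rho>2$. Both have been proved, by quite
different methods.

\stat{Theorem A}{If $f\in U_{2p}^*$, $p\ge1$, then $N(f^{(n)})\ge 2p$ for
$n\ge2$.}

\stat{Theorem B}{For every $p\ge1$ there is $\alpha>0$ such that
$\liminf_{n\to\infty}N(f^{(n)})/n\ge\alpha$ for all $f\in U_{2p}^*$.}

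Theorem A is due to Sheil-Small \cite{SS} for $n=2$ and $f\in U_{2p}$, and to
Edwards and Hellerstein \cite{EH} in general. Theorem B is due to Bergweiler
and Eremenko \cite{BE}. Their $\alpha$ comes from a compactness argument and
has no explicit value. Our main result gives the exact minimum of
$N(f^{(n)})$ over $U_{2p}^*$, and both theorems follow from it.

\stat{Theorem 1}{Let $f\in U_{2p}^*$, $p\ge1$. Then
\begin{equation}\label{main}
N(f^{(n)})\ge 2p\left\lfloor\frac n2\right\rfloor
\quad\mbox{for every } n\ge1 .
\end{equation}
For all $p$ and $n_0$ there is a zero-free function $f\in U_{2p}$ for which
equality holds for all $n\le n_0$.}

We add a few words on related work; a full account is in \cite{ES}.
Theorems A and B rest on a factorization of $f'/f$ found by Levin and
Ostrovskii \cite{LO} and refined by Hellerstein and Williamson \cite{HW}.
We use it too. The inequality of Laguerre and Borel, in the form given in
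Lemma~3 below, yields the upper bound
\begin{equation}\label{upper}
N(f^{(n)})\le N(f)+2pn,\qquad f\in U_{2p}^* .
\end{equation}
If $f$ has infinite order and $N(f)<\infty$, then $N(f^{(n)})=\infty$ for all
$n\ge2$, by the theorems of Bergweiler, Eremenko and Langley \cite{BEL} and
Langley \cite{L}.

The extremal functions in Theorem 1 depend on $n_0$, so more may be true when
$f$ is fixed and $n\to\infty$. Let $N_{\gamma,\delta}(f^{(n)})$ be the number
of zeros of $f^{(n)}$ with $|\Ima z|>\gamma|z|$ and $|z|>n^{1/\rho-\delta}$.
It is shown in \cite{BE} that Theorem B holds for $N_{\gamma,\delta}$, with
some $\gamma=\gamma(p)>0$ and every $\delta>0$, and it is asked there how
$\alpha$ and $\gamma$ depend on $p$. We answer this up to a bounded additive
term.

\stat{Theorem 2}{There is an absolute constant $C$ with the following
property. Let $f\in U_{2p}^*$, $p\ge1$, have order $\rho$, and let $\delta>0$
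and $0\le\theta_1<\theta_2\le\pi$. Then the number $N_n$ of zeros of $f^{(n)}$
in $\{z:\theta_1<\arg z<\theta_2,\ |z|>n^{1/\rho-\delta}\}$ satisfies
$$\limsup_{n\to\infty}\left|\frac{N_n}{n}
-\frac{p(\theta_2-\theta_1)}{\pi}\right|\le C .$$}

Thus the best $\alpha$ for a given $\gamma\in[0,1)$ is
$(4p/\pi)\arccos\gamma+O(1)$, uniformly in $p$ and $\gamma$. In particular
one can take $\gamma=1/p$ and $\alpha=2p-O(1)$, which is close to the upper
bound (\ref{upper}). We do not compute $C$, and Theorem 2 is informative only
for large $p$.

The best constant in Theorem B is
$$\alpha_p:=\inf_{f\in U_{2p}^*}\ \liminf_{n\to\infty}\frac{N(f^{(n)})}{n}.$$
For $f(z)=\exp(z^{2p})$ the quotient $f^{(n)}/f$ is an even or odd polynomial
of degree $(2p-1)n$ with non-negative coefficients, and it vanishes at $0$ to
order less than $2p$. So $N(f^{(n)})=(2p-1)n+O(1)$, and one might guess that
$\alpha_p=2p-1$. This is correct only for $p=1$.

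\stat{Theorem 3}{We have $\alpha_1=1$, and
$\max\{p,\,2p-2C\}\le\alpha_p<2p-1$ for $p\ge2$.}

The exact value of $\alpha_p$ for $p\ge2$ remains open.

Behind Theorem 1 is a fact about polynomials. A non-real zero of multiplicity
$m$ disappears after $m$ differentiations, but it forces non-real zeros of the
derivatives for about twice as long.

\stat{Theorem 4}{Let $f$ be a real polynomial whose distinct zeros in the
upper half-plane have multiplicities $m_1,\dots,m_r$. Then
$$N(f^{(n)})\ge 2\sum_{j=1}^r
\max\left\{m_j-\left\lceil\frac n2\right\rceil,\,0\right\},
\qquad 1\le n\le\deg f .$$
For any $m_1,\dots,m_r$ there is an $f$ with equality for all these $n$.}

For $n=2$ this can also be obtained from Fatou's theorem on attracting fixed
points, applied to $z-f(z)/f'(z)$; see \cite{BEL2} for arguments of that kind.

The proofs have three parts.

\vspace{.1in}
1. {\em A transform which preserves the number of non-real zeros}
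(Section~3). For $n=2k$ we consider, up to a constant factor, the divided
difference $\Psi$ of $f$ with $k+1$ nodes at $z$ and $k$ nodes at $\bar z$.
It has the form $W_x-iW_y$, where $W_{xx}+W_{yy}+(2k/y)W_y=0$ is the equation
of axially symmetric potential theory \cite{W}. An index count shows that for
a polynomial $f$, the functions $\Psi$ and $f^{(n)}$ have equally many
non-real zeros. An index count for polynomial solutions of this equation was
used recently by Duan \cite{D} in a problem on point charges; see also
\cite{BK}. What makes it useful here is that a non-real zero of $f$ of
multiplicity $m$ is a zero of $\Psi$ of order at least $m-k$, rather than
$m-2k$.

\vspace{.1in}
2. {\em Approximation} (Section~4). A function in $U_{2p}^*$ is a limit of
polynomials which have at most $p$ distinct large zeros in the upper
half-plane. In passing to the $n$-th derivative such a polynomial loses at
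least $2pn$ large non-real zeros. In passing to $\Psi$ it loses at most $pn$.
The difference must appear in a bounded region.

\vspace{.1in}
3. {\em Rescaling and saddle points} (Sections~5--7). For Theorems 2 and 3 we
use the rescaling and the saddle point method of \cite{BE}. There the
asymptotics of the rescaled derivatives are found near infinity. We continue
them inwards along about $p$ curves, using circles which may cross the real
axis, and find almost $n$ zeros between adjacent curves.

\sect{2. Preliminaries}

Let $H$ be the upper half-plane, and let $\NN$ be the class of holomorphic
functions $\psi\not\equiv0$ in $H$ with $\Ima\psi\ge0$. Such functions have no
zeros, and we take $\arg\psi\in[0,\pi]$.

\stat{Lemma 1}{For $\psi\in\NN$ and $z,\zeta\in H$ we have
$$\left|\frac{\psi'}{\psi}(z)\right|\le\frac1{\Ima z},\qquad
\left|\Big(\frac{\psi'}{\psi}\Big)'(z)\right|\le\frac4{(\Ima z)^2},\qquad
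\left|\frac{\psi(\zeta)}{\psi(z)}\right|\le
2+\frac{|z-\zeta|^2}{\Ima z\,\Ima\zeta}.$$}

The first inequality follows from the Schwarz--Pick lemma. It gives the second
by Cauchy's estimate, and the third by integration along a hyperbolic
geodesic. In particular $|\psi(z)|\ge c/|z|$, with $c>0$, for large $z$ in any
Stolz angle $\epsilon\le\arg z\le\pi-\epsilon$.

We quote the Levin--Ostrovskii factorization in the form proved in
\cite[Lemma 4]{BE}.

\stat{Lemma 2}{If $h\in U_{2p}$ is not constant, then $h'/h=P_0\psi_0$, where
$\psi_0\in\NN$ and $P_0$ is a real polynomial of degree $2p$ with negative
leading coefficient.}

For $f=Ph\in U_{2p}^*$ we thus have
\begin{equation}\label{L}
L:=f'/f=P_0\psi_0+P'/P .
\end{equation}

For a real entire function $f$, let $n(R,f)$ and $Z(f;a,b)$ be the numbers of
its zeros in $|z|<R$ and in the interval $(a,b)$. If $x$ is real and
$f(x)f'(x)\ne0$, put $v(f,x)=1$ if $f'(x)/f(x)>0$, and $v(f,x)=0$ otherwise.
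Since $f'/f$ changes sign from $-$ to $+$ at each real zero of $f$, we have
Rolle's theorem in the form
\begin{equation}\label{rolle}
Z(f';a,b)-Z(f;a,b)\ge v(f,a)-v(f,b).
\end{equation}
The next lemma is essentially known, see \cite{EH,HW}. We prove it in the
form we need.

\stat{Lemma 3}{Let $f\in U_{2p}^*$, $p\ge1$. If $R$ is large and $ff'\neq0$ at
$\pm R$, then $ff'\ne0$ on $|z|=R$, and
\begin{equation}\label{wind}
n(R,f')-n(R,f)=2p-v(f,R)+v(f,-R).
\end{equation}
Moreover, $N(f')\le N(f)+2p$ and $f'\in U_{2p}^*$.}

{\em Proof.} Write $L=P_0(\psi_0+r)$ with $r=P'/(PP_0)$. Either $r\equiv0$, or
$r(z)\sim cz^{-2p-1}$ with $c<0$. In the second case $\Rea r'>0$ for large $z$
in two narrow sectors about the real axis, so $\Ima r>0$ in their upper
halves. In the rest of $H$ we have $r=o(\psi_0)$ by Lemma 1. Hence $\psi_0+r$
omits the ray $\{-it:t\ge0\}$ for large $z\in H$. On the upper half of the
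circle $|z|=R$ it therefore has a continuous argument in $(-\pi/2,3\pi/2)$.
Since $P_0(\pm R)<0$, this argument equals $\pi v(f,\pm R)$ at $\pm R$.
Symmetry and the argument principle give (\ref{wind}). Subtracting
(\ref{rolle}) for $(-R,R)$ gives $N(f')\le N(f)+2p$.

So $f'\in U_{2p'}^*$ for some $p'$, and $f''/f'=P_1\psi_1+O(1/z)$ as in
(\ref{L}), with $\deg P_1=2p'$. In Stolz angles $L\sim P_0\psi_0$, and Lemma 1
and Cauchy's estimate give $|L|\ge c|z|$ and $L'/L=O(1/z)$. As
$f''/f'=L+L'/L$, we get $P_0\psi_0\sim P_1\psi_1$ there. Thus
$2(p-p')\arg z+\arg\psi_0-\arg\psi_1$ stays close to one multiple $2\pi m$ of
$2\pi$ along a large circular arc $\epsilon\le\arg z\le\pi-\epsilon$. For
small $\epsilon$, one end of the arc gives $m=0$ and the other gives $m=p-p'$.
Hence $p'=p$. \hfill$\Box$

\vspace{.1in}
The last lemma is the saddle point method; compare \cite[Section 4]{BE}.

\stat{Lemma 4}{Let $Q_n$ be holomorphic functions converging uniformly to $Q$
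near a point $s$. Put $q=Q'$, assume $q(s)\ne0$, and put
$$F(z)=z-1/q(z),\qquad w_0=F(s).$$
Let $\Gamma$ be a sufficiently short smooth arc through $s$, along which
$\Rea Q(\zeta)-\log|\zeta-w_0|$ has a non-degenerate maximum at $s$. Then,
uniformly for $w$ near $w_0$,
$$\frac1{2\pi i}\int_\Gamma\frac{e^{nQ_n(\zeta)}\,d\zeta}{(\zeta-w)^{n+1}}
=\frac{c(w)+o(1)}{\sqrt n}\,e^{nh_n(w)} .$$
Here $c$ is continuous and zero-free, and the $h_n$ are holomorphic and
converge to a function $h$ which satisfies, for $z$ near $s$,
$$h(F(z))=Q(z)+\log q(z),\qquad h'(F(z))=q(z).$$}

{\em Proof.} The function $\Phi(\zeta)=Q(\zeta)-\log(\zeta-w_0)$ has
$\Phi'(s)=0$, and the hypothesis implies $\Phi''(s)=q(s)^2F'(s)\ne0$. For
large $n$ and $w$ near $w_0$, the function
$\Phi_{n,w}(\zeta)=Q_n(\zeta)-\log(\zeta-w)$ therefore has a single critical
point $s_n(w)$ near $s$, and $s_n\to F^{-1}$. Let $h_n(w)$ be the critical
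value. The formulas for $h$ follow, since $qF'=q+q'/q$.

Translate $\Gamma$ by $s_n(w)-s$. On the new arc
$\Rea\Phi_{n,w}(\zeta)\le\Rea h_n(w)-c_0|\zeta-s_n(w)|^2$, with $c_0>0$
independent of $n$ and $w$. The segments joining the old and new endpoints
contribute exponentially less than $e^{nh_n(w)}$. On the new arc we substitute
$t/\sqrt n$ for the arc length measured from $s_n(w)$, and dominated
convergence leads to a non-zero Gaussian integral. \hfill$\Box$

\sect{3. Polynomials with multiple zeros}

Fix an integer $k\ge1$. For a real entire function $g$ and $z=x+iy$ define
$$\Psi_g(z)=\int_{-1}^1 g(x+ity)\,(1+t)^k(1-t)^{k-1}\,dt .$$
This function is real-analytic in the plane. On the real axis it is a positive
constant times $g$. Since $g$ is real, the substitution $t\mapsto-t$ gives
$$\Psi_g(z)-\overline{\Psi_g(z)}=\int_{-1}^1g(x+ity)\,2t(1-t^2)^{k-1}\,dt .$$
Now $\partial(x+ity)/\partial\bar z=(1-t)/2$, so an integration by parts yields
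\begin{equation}\label{dbar}
\frac{\partial\Psi_g}{\partial\bar z}
=\frac12\int_{-1}^1g'(x+ity)(1-t^2)^k\,dt=\frac ky\,\Ima\Psi_g,\qquad y\ne0 .
\end{equation}
The {\em index} of an isolated zero of $\Psi_g$ is the winding number of
$\Psi_g$ along a small circle about it.

\stat{Lemma 5}{Let $g\not\equiv0$. The zeros of $\Psi_g$ are isolated. At a
non-real zero the index equals the order of vanishing of $\Psi_g$. The real
zeros of $\Psi_g$ are those of $g$, and their indices are their multiplicities
as zeros of $g$. If $g$ is a polynomial, the sum of all indices is $\deg g$.}

{\em Proof.} Let $z_0$ be a non-real zero, and consider the lowest non-zero
homogeneous term, of degree $\mu\ge1$, in the Taylor series of $\Psi_g$ at
$z_0$. The right side of (\ref{dbar}) is $O(|z-z_0|^\mu)$, so this term is
annihilated by $\partial/\partial\bar z$. Thus
$\Psi_g(z)=c(z-z_0)^\mu+O(|z-z_0|^{\mu+1})$ with $c\ne0$, and $z_0$ is an
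isolated zero of index $\mu$.

Write $\Psi_\mu$ for the transform of $z^\mu$. It is homogeneous of degree
$\mu$ and its non-real zeros are isolated, so it has no zeros in
$\C\setminus\{0\}$. Let $\iota_\mu$ be its winding number along the unit
circle. If $x_0$ is a real zero of $g$ of multiplicity $\mu$, then
$\Psi_g(z)=c\Psi_\mu(z-x_0)+O(|z-x_0|^{\mu+1})$ with $c\neq0$, so $x_0$ is an
isolated zero of index $\iota_\mu$. If $g$ is a polynomial of degree $\mu$,
then $\Psi_g=c\Psi_\mu+O(|z|^{\mu-1})$ at infinity, so the sum of all indices
is $\iota_\mu$.

It remains to show that $\iota_\mu=\mu$. We have $\Psi_1=ax+iby$ with $a,b>0$,
so $\iota_1=1$. Take a polynomial $g$ of degree $\mu$ with $\mu$ simple real
zeros. Since non-real zeros have positive index, we get $\iota_\mu\ge\mu$. On
the other hand $\Psi_\mu$ is a form of degree $\mu$ in $z$ and $\bar z$. Hence
$e^{i\mu\theta}\Psi_\mu(e^{i\theta})$ is a polynomial in $e^{i\theta}$ of
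degree at most $2\mu$, and $\iota_\mu\le\mu$. \hfill$\Box$

\vspace{.1in}
From now on zeros of $\Psi_g$ are counted with their indices. By Lemma 5, for
a polynomial $g$ the function $\Psi_g$ has exactly $N(g)$ non-real zeros.

\stat{Lemma 6}{Let $f$ be a real polynomial with a non-real zero $z_0$ of
multiplicity $m>k$, and let $g=f^{(2k)}$. Then $\Psi_g$ has a zero of index at
least $m-k$ at $z_0$.}

{\em Proof.} Put $\phi(t)=f(x+ity)$ and $u(t)=(1+t)^k(1-t)^{k-1}$. As
$u^{(2k)}=0$, repeated integration by parts gives
$$(iy)^{2k}\Psi_g(z)=\int_{-1}^1\phi^{(2k)}u\,dt
=\sum_{j=0}^{2k-1}(-1)^{j+1}\Big[\phi^{(j)}u^{(2k-1-j)}\Big]_{-1}^{1}.$$
The terms with $j>k$ vanish, because $u$ has zeros of order at least $k-1$ at
$\pm1$. The other terms are constant multiples of $y^jf^{(j)}(z)$ and
$y^jf^{(j)}(\bar z)$ with $j\le k$. Since $f$ is real, all of them are
$O(|z-z_0|^{m-k})$. Now apply Lemma 5. \hfill$\Box$

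\vspace{.1in}
{\em Proof of Theorem 4.} For $n=2k$ the inequality follows from Lemmas 5
and~6. For $n=2k-1$ there is nothing to prove unless some $m_j>k$, and then we
use $N(f^{(2k-1)})\ge N(f^{(2k)})$.

For equality take $f_\epsilon(z)=\prod_j((z-j)^2+\epsilon^2)^{m_j}$ with
small $\epsilon>0$. The polynomial $f_0$ has only real zeros. So the zeros of
$f_0^{(n)}$ are real, and they are simple except for the points $j$ with
$2m_j-n\ge2$, where the multiplicity is $2m_j-n$. The simple zeros remain real
under a small real perturbation. Near an exceptional point $j$ we substitute
$z=j+\epsilon\zeta$. The $2m_j-n$ nearby zeros of $f_\epsilon^{(n)}$ then tend
to the zeros of $(d/d\zeta)^n(\zeta^2+1)^{m_j}$. These lie on the imaginary
axis, and $0$ is a zero, a simple one, exactly when $n$ is odd. So the point
$j$ contributes $2(m_j-\lceil n/2\rceil)$ non-real zeros. \hfill$\Box$

\sect{4. Approximation by polynomials and proof of Theorem 1}

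\stat{Lemma 7}{Let $f=Ph$ with $h\in U_{2p}$. Then $f$ is a locally uniform
limit of real polynomials $f_\nu$, each of which has at most $p$ distinct zeros
in $H$ besides those of $P$.}

{\em Proof.} Truncate the canonical product of $h$ and multiply by
$\exp(-\epsilon z^{2p+2})$. This shows that $h$ is a limit of functions $Se^T$,
where $S$ is a real polynomial with real zeros, and $T$ is a real polynomial of
degree $2p+2$ with negative leading coefficient. Next,
$e^T=\lim_{m\to\infty}(1+T/m)^m$. For large $m$ the polynomial $1+T/m$ is
positive at $0$ and negative near $\pm\infty$. So it has at least two real
zeros, and at most $p$ zeros in $H$. \hfill$\Box$

\vspace{.1in}
{\em Proof of Theorem 1.} Let first $n=2k$. Put $g=f^{(n)}$ and
$g_\nu=f_\nu^{(n)}$, with $f_\nu$ from Lemma 7. By Lemma 3 we can fix $R$ such
that the non-real zeros of $f$ and $g$ lie in $|z|<R$, none of
$f,\dots,f^{(n)}$ vanishes on $|z|=R$, and (\ref{wind}) holds for each of
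$f,\dots,f^{(n-1)}$. For large $\nu$, formula (\ref{wind}) then also holds for
each of the polynomials $\phi=f_\nu^{(j)}$, $0\le j<n$, by Hurwitz's theorem.

Since $\deg\phi'=\deg\phi-1$, the number of zeros in $|z|>R$ changes by
$$-1-2p+v(\phi,R)-v(\phi,-R)$$
when we pass from $\phi$ to $\phi'$. We have $v(\phi,x)=1$ and $v(\phi,-x)=0$
for large $x$. So by (\ref{rolle}) the number of real zeros in $|z|>R$ changes
by at least
$$-1+v(\phi,R)-v(\phi,-R).$$
Let $N^*$ count the non-real zeros in $|z|>R$. We have shown that
$N^*(\phi')\le N^*(\phi)-2p$, and therefore
\begin{equation}\label{loss}
N^*(g_\nu)\le N^*(f_\nu)-4pk .
\end{equation}

Around the real zeros of $g$ in $(-R,R)$ choose disjoint closed discs,
contained in $|z|<R$, which contain no other zeros of $g$ or $\Psi_g$. Let $D$
be their union. We have $g_\nu\to g$ and $\Psi_{g_\nu}\to\Psi_g$ locally
uniformly. By Lemma 5 and the stability of winding numbers, $g_\nu$ and
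$\Psi_{g_\nu}$ have equally many zeros in $D$ when $\nu$ is large. They also
have equally many zeros in $\C$, and the same real zeros. So they have equally
many non-real zeros outside $D$.

For $g_\nu$ this number is $N(g)+N^*(g_\nu)$, by Hurwitz's theorem. For
$\Psi_{g_\nu}$ it is at least $N^*(f_\nu)-2pk$ by Lemma 6, because $f_\nu$ has
at most $2p$ distinct non-real zeros in $|z|>R$. With (\ref{loss}) we obtain
$$N(g)\ge N^*(f_\nu)-2pk-N^*(g_\nu)\ge 2pk .$$
This is (\ref{main}) for $n=2k$. For $n=2k-1$, Lemma 3 gives
$N(f^{(2k-1)})\ge N(f^{(2k)})-2p\ge 2p(k-1)$.

To see that (\ref{main}) is sharp, let $T$ be a monic real polynomial of degree
$2p$ with $2p-1$ distinct real critical points. Of these, $p$ are minima. Let
$f=e^{\lambda T}$ with $\lambda>0$. Then $f\in U_{2p}$, and $f^{(n)}$ has
$(2p-1)n$ zeros. At each critical point $c$,
$$f(c+\zeta/\sqrt\lambda)/f(c)\to\exp(T''(c)\zeta^2/2),\qquad\lambda\to\infty .$$
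The $n$-th derivative of the limit has $n$ simple zeros, those of a rescaled
Hermite polynomial. They are real if $T''(c)<0$. They lie on the imaginary axis
if $T''(c)>0$, and then $2\lfloor n/2\rfloor$ of them are non-real. For large
$\lambda$ this accounts for all zeros of $f^{(n)}$. By symmetry, a zero which
tends to a simple real zero is itself real. Hence
$N(f^{(n)})=2p\lfloor n/2\rfloor$ for all $n\le n_0$ if $\lambda$ is large.
\hfill$\Box$

\sect{5. Beginning of the proof of Theorem 2: rescaling}

It is enough to prove that
\begin{equation}\label{goal}
\liminf_{n\to\infty}\frac{N_n}{n}\ge\frac{p(\theta_2-\theta_1)}{\pi}-C_0
\end{equation}
with an absolute constant $C_0$. Indeed, (\ref{goal}) for the sectors
$(0,\theta_1)$ and $(\theta_2,\pi)$, together with (\ref{upper}), gives the
upper bound with $C=2C_0$. We let $n$ run through a sequence which realizes the
lower limit, and may pass to subsequences. Put $M=2p+1$.

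We rescale as in \cite[Section 3]{BE}. By (\ref{L}) and Lemma 1,
$r|L(ir)|\to\infty$ as $r\to\infty$. So there are $a_n\to\infty$ with
$a_n|L(ia_n)|=n$. The standard estimate $r|L(ir)|\le r^{\rho+o(1)}$ shows that
\begin{equation}\label{an}
a_n\ge n^{1/\rho-\delta/2}\quad\mbox{for large } n .
\end{equation}
Put $q_n(z)=a_nL(a_nz)/n$. By (\ref{L}),
\begin{equation}\label{qn}
zq_n(z)=-S_n(z)\psi_n(z)+o(1)
\end{equation}
locally uniformly in $\C\setminus\{0\}$. Here the $S_n$ are real polynomials of
degree $M$ tending to $z^M$, and $\psi_n\in\NN$ is a positive multiple of
$\psi_0(a_nz)$. Since $|\psi_n(i)|\to1$, we may assume by Lemma 1 that
$\psi_n\to\psi\in\NN$. Then $q_n\to q:=-z^{2p}\psi$ in $H$. Define
$$\chi(z)=\int_0^1t^{2p}\psi(tz)\,dt,\qquad Q(z)=-z^M\chi(z).$$
The integral converges because $\psi(tz)=O(1/t)$. We have $Q'=q$ and
$\chi\in\NN$.

Let $f_n$ be the constant multiple of $f(a_nz)$ with $f_n(i)=e^{nQ(i)}$. Then
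$|f_n(\bar z)|=|f_n(z)|$, and on compact subsets of $H$ we have $f_n=e^{nQ_n}$
with $Q_n\to Q$. We shall count the zeros of
$$g_n:=f_n^{(n)} .$$

We first bound $f_n$ near the real axis. For $\zeta\ne0$ define $\zeta^*$ as
follows: reflect $\zeta$ into the closed upper half-plane if necessary, and
then rotate it by the least angle into the sector
$1/M\le\arg z\le\pi-1/M$.

\stat{Lemma 8}{Locally uniformly in $\C\setminus\{0\}$,
$$\frac1n\log|f_n(\zeta)|\le 13\,|Q(\zeta^*)|+o(1).$$}

{\em Proof.} This is clear if $\zeta^*=\zeta$ or $\zeta^*=\bar\zeta$. Let
$\zeta=re^{i\theta}$ with $0<\theta<1/M$ and $r$ in a compact subset of
$(0,\infty)$. For large $n$ we have $\Rea S_n(\zeta)>0$ and
$|\Ima S_n(\zeta)|\le2M\theta r^M$. Integrating the first inequality of Lemma 1
along $|z|=r$ gives $|\psi_n(\zeta)|\le2|\psi_n(\zeta^*)|/(M\theta)$. By
(\ref{qn}),
\begin{align*}
\frac1n\frac{\partial}{\partial\theta}\log|f_n(re^{i\theta})|
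&=\Rea S_n\,\Ima\psi_n+\Ima S_n\,\Rea\psi_n+o(1)\\
&\ge-4|\zeta^*q(\zeta^*)|+o(1).
\end{align*}
Lemma 1 for $\chi$ gives
$|\zeta^*q(\zeta^*)|\le(M+1/\sin(1/M))|Q(\zeta^*)|\le3M|Q(\zeta^*)|$.
Integration from $\theta$ to $1/M$ proves the claim, and it extends to
$\theta=0$ by continuity. Near the negative axis $\Rea S_n<0$, and the same
argument bounds the $\theta$-derivative from above. \hfill$\Box$

\vspace{.1in}
From here to the end of Section 6, the letter $K$ and the symbol $O$ involve
only absolute constants. The symbol $o(1)$ refers to $n\to\infty$. Put
$$d(s)=M\sin\arg s,\qquad\varepsilon(d)=\frac1M+d^{-3/2}.$$

\stat{Lemma 9}{Let $s\in H$ and $d=d(s)\ge1$. Uniformly for
$|\zeta-s|\le|s|/2$,
$$\frac1n\log|f_n(\zeta)|\le|Q(s)|\exp\left(
\Rea\frac{q(s)(\zeta-s)}{Q(s)}
+K\varepsilon(d)M^2\Big|\frac\zeta s-1\Big|^2\right)+o(1).$$}

{\em Proof.} Put $X=|\zeta-s|/\Ima s=(M/d)|\zeta/s-1|$ and
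$Y=\Rea\big((\zeta-s)\chi'(s)/\chi(s)\big)$. By Lemma 1, $|Y|\le X$.

If $X\le1/2$, then the left side is at most $|\zeta|^M|\chi(\zeta)|+o(1)$, and
Taylor's formula with Lemma 1 gives $\log|\chi(\zeta)/\chi(s)|\le Y+KX^2$.

If $X>1/2$, then the left side is at most $13|\zeta|^M|\chi(\zeta^*)|+o(1)$.
We have $\Ima\zeta^*\ge|s|/(4M)=\Ima s/(4d)$ and $|\zeta^*-s|\le(X+2)\Ima s$.
So Lemma 1 gives
$$\log\frac{13|\chi(\zeta^*)|}{|\chi(s)|}\le\log\big(26+52d(X+2)^2\big)
\le Y+K\sqrt d\,X^2 .$$

In both cases it remains to add the inequality
$$M\log\Big|\frac\zeta s\Big|\le\frac M2\Big(\Big|\frac\zeta s\Big|^2-1\Big)
=M\Rea\frac{\zeta-s}{s}+\frac M2\Big|\frac\zeta s-1\Big|^2$$
and to use $q/Q=M/s+\chi'/\chi$. \hfill$\Box$

\sect{6. Counting zeros by the saddle point method}

{\em The coordinate $\log Q$.} The function
$\Lambda(s)=M\log s+\log\chi(s)-\pi i$ is a branch of $\log Q$ in $H$, and
$M\arg s-\pi\le\Ima\Lambda(s)\le M\arg s$. By Lemma 1,
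\begin{equation}\label{Lam}
|s\Lambda'(s)-M|\le\frac M{d(s)},\qquad
|s^2\Lambda''(s)|\le M+\frac{4M^2}{d(s)^2}.
\end{equation}
In the variable $\log s$, the sector $d(s)>2$ is a strip in which the
derivative of $\Lambda$ has real part greater than $M/2$. So $\Lambda$ is
univalent in this sector, and $\Rea\Lambda\to\pm\infty$ at its two ends. On
its two sides we have $\Ima\Lambda\le\pi$ and $\Ima\Lambda\ge(M-2)\pi$,
respectively. Hence the inverse $\sigma=\Lambda^{-1}$ is defined for
$\pi<\Ima\tau<(M-2)\pi$.

For $\tau=\xi+i\eta$ put
$$l=l(\eta)=\min\{\eta-M\theta_1,\ M\theta_2-\eta\}.$$
If $l>10$, then $s=\sigma(\tau)$ is defined, $\eta\le M\arg s\le\eta+\pi$, and
$d(s)\ge l/3$. By (\ref{Lam}),
\begin{equation}\label{bk}
\beta:=\frac{\sigma'}{\sigma}=\frac{1+O(1/l)}{M},\qquad
\kappa:=\frac{\sigma''}{\sigma'}=-\frac{\Lambda''(s)}{\Lambda'(s)^2}
=O(\varepsilon(l)).
\end{equation}
Since $Q(\sigma(\tau))=e^\tau$, the function $F(z)=z-1/q(z)$ satisfies
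\begin{equation}\label{Fs}
F(\sigma)=\sigma-e^{-\tau}\sigma',\qquad
Q(\sigma)+\log q(\sigma)=e^\tau+\tau-\log\sigma' .
\end{equation}

Let $A$ be a large absolute constant. The constants in $K$ and $O$ will not
depend on $A$. Define
$$\Omega=\{\xi+i\eta:\ l(\eta)\ge A^2,\ \ A\varepsilon(l(\eta))\le e^\xi\le A\}.$$
As $l\le\pi M/2$, we have $\varepsilon(l)\le2/A^2$ whenever $l\ge A^2$. Choose
a smooth function $b$ with $0\le b\le1$ and $|b'|\le2$, such that $b(\xi)=0$
for $\xi\le\log A-1$ and $b(\log A)=1$. Put
$$G(\tau)=\sigma(\tau)-\omega(\tau)\sigma'(\tau),\qquad
\omega(\tau)=e^{-\xi}\big(1-b(\xi)+b(\xi)e^{-i\eta}\big).$$
By (\ref{Fs}), $G=F\circ\sigma$ on the lines $\eta=2\pi j$, $j$ an integer, and
on the line $\xi=\log A$.

\stat{Lemma 10}{If $A$ is large, then $G$ is an injective, sense-preserving map
of $\Omega$ into the sector $\{w\ne0:\theta_1<\arg w<\theta_2\}$.}

{\em Proof.} In $\Omega$ we have $|\omega|\le1/(A\varepsilon(l))$. By
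(\ref{bk}), both $\omega\beta$ and $\omega\kappa$ are $O(1/A)$. So we may define
$\log G=\log\sigma+\log(1-\omega\beta)$, and
$$\frac{\partial\log G}{\partial\xi}
=\frac{\beta(1-\omega\kappa-\omega_\xi)}{1-\omega\beta},\qquad
\frac{\partial\log G}{\partial\eta}
=\frac{i\beta(1-\omega\kappa+i\omega_\eta)}{1-\omega\beta}.$$
For $\xi\le\log A-1$ we have $-\omega_\xi=\omega>0$ and $\omega_\eta=0$. For
$\xi\ge\log A-1$ the quantities $\omega,\omega_\xi,\omega_\eta$ are $O(1/A)$.
So the two partial derivatives are non-zero, with arguments $O(1/A)$ and
$\pi/2+O(1/A)$. In particular the Jacobian is positive.

Any two points of $\Omega$ can be joined in $\Omega$ by a horizontal segment
followed by a vertical one, starting from the point with smaller real part. The
increments of $\log G$ along these segments lie in narrow double sectors about
the real and the imaginary axis, so they cannot cancel. Thus $\log G$ is
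injective.

Finally, $M\Ima(\omega\beta)=O(\omega/l)=O(\sqrt l\,)$ for $\xi\le\log A-1$,
and $M\omega\beta=O(1)$ otherwise. Hence
$|M\Ima\log G-\eta|\le K\sqrt l<l$, and so $\theta_1<\Ima\log G<\theta_2$. This
also shows that $G$ itself is injective. \hfill$\Box$

\stat{Lemma 11}{Let $A$ be large, and let $\tau\in\Omega$ lie on a line
$\eta=2\pi j$ or on the line $\xi=\log A$. Put $s=\sigma(\tau)$ and $w_0=F(s)$.
Then, uniformly for $w$ near $w_0$,
$$g_n(w)=\frac{n!}{\sqrt n}\,(c(w)+o(1))\,e^{nh_n(w)},$$
with $c$ and $h_n$ as in Lemma 4.}

{\em Proof.} We use Cauchy's formula on the circle with centre $w_0$ through
$s$,
$$\zeta=s+(e^{i\vartheta}-1)/q(s),\qquad|\vartheta|\le\pi .$$
By Lemma 4 it suffices to show that on this circle
\begin{equation}\label{circ}
\frac1n\log|f_n(\zeta)|\le\Rea Q(s)-c_0\vartheta^2+o(1)
\end{equation}
uniformly, for some $c_0>0$ which may depend on $s$. Note that
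$|e^{i\vartheta}-1|^2=2(1-\cos\vartheta)$ and
$|\zeta/s-1|=|e^{i\vartheta}-1|\,|\beta|e^{-\xi}=O(1/A)$.

If $\eta=2\pi j$, then $Q(s)=\lambda:=e^\xi\ge A\varepsilon(l)$. The exponent
in Lemma 9 is at most
$$-\frac{1-\cos\vartheta}{\lambda}\Big(1-\frac{K\varepsilon(l)}{\lambda}\Big)
\le-\frac{1-\cos\vartheta}{2\lambda},$$
and (\ref{circ}) follows.

If $\xi=\log A$, then $|Q(s)|=A$ and $|q(s)|\ge AM/(2|s|)$. The circle lies in
the disc $|\zeta-s|\le4|s|/(AM)$, which is contained in the sector $d>2$. In
this disc (\ref{Lam}) gives $|Q|\le KA$ and
$$|Q''|=|Q|\,|\Lambda'^2+\Lambda''|\le KAM^2/|s|^2\le K|q(s)|^2/A .$$
By Taylor's formula, $\Rea(Q(\zeta)-Q(s))\le-(1-\cos\vartheta)(1-K/A)$. This
again gives (\ref{circ}). \hfill$\Box$

\vspace{.1in}
{\em Conclusion of the proof of Theorem 2.} Let $J$ be the set of integers $j$
such that $l\ge A^2$ on $[2\pi j,2\pi j+2\pi]$. For $j\in J$ put
$\varepsilon_j=\varepsilon(l(2\pi j))$. Then
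\begin{equation}\label{sum}
\#J\ge\frac{M(\theta_2-\theta_1)}{2\pi}-A^2,\qquad
\sum_{j\in J}\varepsilon_j\le K .
\end{equation}
For $\lambda_j\in[2A\varepsilon_j,3A\varepsilon_j]$ we have $\lambda_j\le6/A$,
and the rectangle
$$\Pi_j=\{\xi+i\eta:\ \log\lambda_j\le\xi\le\log A,\ \
2\pi j\le\eta\le2\pi j+2\pi\}$$
lies in $\Omega$. The $g_n$ have countably many zeros altogether and $G$ is
injective. So we can choose $\lambda_j$ such that the image of the left side of
$\Pi_j$ contains none of them. We estimate the increment of $\arg g_n(G(\tau))$
along $\partial\Pi_j$, starting at the corner $\tau_j=\log\lambda_j+2\pi ij$.

Lemma 11 applies at every point of the bottom, right and top sides. By
compactness, $g_n\circ G$ has no zeros on these sides for large $n$, and
$g_n'(G)/(ng_n(G))\to q(\sigma)$ uniformly on them. Since
$q\,dF=d(Q+\log q)$, formulas (\ref{Fs}) and (\ref{bk}) show that the increment
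along these three sides is
\begin{equation}\label{three}
n\Ima\Big[e^\tau+\tau-\log\sigma'(\tau)\Big]_{\tau_j}^{\tau_j+2\pi i}+o(n)
=n\big(2\pi+O(\varepsilon_j)+o(1)\big).
\end{equation}

On the left side we use Backlund's method \cite[\S9.4]{T}. There $G$ coincides
with the holomorphic function $G_j=\sigma-\sigma'/\lambda_j$. Let
$s=\sigma(\tau_j)$, $w_0=F(s)=G_j(\tau_j)$, and
$r=1/|q(s)|=|\sigma'(\tau_j)|/\lambda_j$. In the disc $|\tau-\tau_j|\le4\pi$ we
have $\kappa=O(\varepsilon_j)$. Therefore
$$|G_j'|=|\sigma'|\,|1-\kappa/\lambda_j|\le2|\sigma'(\tau_j)|=2\lambda_jr,\qquad
|G_j-w_0|\le8\pi\lambda_jr\le r/2 .$$
Cauchy's formula on the circle $|\zeta-w_0|=r$ and (\ref{circ}) give, in this
disc,
$$|g_n(G_j(\tau))|\le n!\,r^{-n}e^{nQ(s)+o(n)}(1-8\pi\lambda_j)^{-n-1}.$$
On the other hand $|g_n(w_0)|=n!\,r^{-n}e^{nQ(s)+o(n)}$ by Lemma 11. So the
function $\phi_n(t)=g_n(G_j(\tau_j+it))/g_n(w_0)$ satisfies $\phi_n(0)=1$ and
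$|\phi_n(t)|\le e^{K\lambda_jn}$ for $|t|\le4\pi$ and large $n$. Jensen's
formula for $\phi_n(t)+\overline{\phi_n(\bar t)}$ shows that $\Rea\phi_n$ has at
most $K\lambda_jn$ zeros on $[0,2\pi]$. Hence the increment along the left side
has modulus at most $\pi(K\lambda_jn+1)$.

By (\ref{three}), Lemma 10 and the argument principle, $g_n$ has at least
$n(1-KA\varepsilon_j)$ zeros in the interior of $G(\Pi_j)$ for large $n$. These
interiors are disjoint, and they lie in a compact subset of the sector
$\{w\neq0:\theta_1<\arg w<\theta_2\}$. By (\ref{an}), the corresponding zeros
$a_nw$ of $f^{(n)}$ are counted in $N_n$ when $n$ is large. Summing over $j$
and using (\ref{sum}), we obtain (\ref{goal}) with $C_0=A^2+KA$. \hfill$\Box$

\sect{7. An example and proof of Theorem 3}

The lower bounds in Theorem 3 follow from Theorems 1 and 2, and the function
$\exp(z^2)$ shows that $\alpha_1\le1$. Let $p\ge2$. We construct
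$f\in U_{2p}$ with $\liminf N(f^{(n)})/n<2p-1$.

Put $E(z)=(1-z)\exp(z+z^2/2+\dots+z^p/p)$, $r_j=j!$, $m_j=2^jr_j^{2p}$, and
$$f(z)=\prod_{j=1}^\infty E(z^2/r_j^2)^{m_j},\qquad\mbox{so that}\qquad
\frac{f'(z)}{f(z)}=2z^{2p+1}\sum_{j=1}^\infty\frac{2^j}{z^2-r_j^2}.$$
Since $\sum m_jr_j^{-2p-2}<\infty$ and $\sum m_jr_j^{-2p}=\infty$, we have
$f\in U_{2p}$. The function $f$ is even, and non-negative on $\R$.

Fix a small $t>0$. Let $n$ run through the integers
$\lfloor2t^{2p}m_k\rfloor$, $k\to\infty$, and let $f_n$ be a positive multiple
of $f(tr_kz)$. Locally uniformly in $0<|z|<1/t$,
$$\frac{f_n'(z)}{nf_n(z)}\to q(z):=z^{2p-1}\Big(1-\frac{t^2z^2}{1-t^2z^2}\Big).$$
We choose the multiples so that $n^{-1}\log|f_n|\to\Rea Q$ there, where
$$Q(z)=\int_0^zq(\zeta)\,d\zeta
=\frac{z^{2p}}{2p}-t^2\frac{z^{2p+2}}{2p+2}+O(t^4).$$
Put $b=4p$. By the argument principle $f_n$ has $o(n)$ zeros in $|z|<b$.

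We claim that $f_n^{(j)}(b)>0$ for $0\le j\le n$. Write
$f_n(b+z)=\sum A_jz^j$ and $(f_n'/f_n)(b+z)=\sum B_jz^j$. We have
$b^{2p-1}>10$ and $(b+1)^{2p-1}<2b^{2p-1}$. So for small $t$ and large $n$ we
get $B_0\ge10n$ and, by Cauchy's estimate on $|z|=1$, $|B_j|\le2B_0$. Also
$A_0>0$. If $j<n$ and $A_i\ge5A_{i-1}$ for $1\le i\le j$, then
$$(j+1)A_{j+1}=\sum_{i=0}^jB_iA_{j-i}
\ge B_0A_j\Big(1-2\sum_{i\ge1}5^{-i}\Big)\ge5nA_j .$$
Thus $A_{j+1}\ge5A_j$, and the claim follows by induction.

For $\phi=f_n^{(j)}$ with $j<n$ we now have $v(\phi,b)=1$, and $v(\phi,-b)=0$
because $f_n$ is even. From (\ref{wind}), and (\ref{rolle}) for $(-R,-b)$ and
$(b,R)$, we get
$$N(\phi')+Z(\phi';-b,b)\le N(\phi)+Z(\phi;-b,b)+2p-1 .$$
Summing over $j$ gives
\begin{equation}\label{ex}
N(f^{(n)})\le(2p-1)n-Z(f_n^{(n)};-b,b)+o(n).
\end{equation}

It remains to find many real zeros of $f_n^{(n)}$ near $0$. For $t=0$ the
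critical points of $Q(\zeta)-\log\zeta$ are the roots $\omega$ of
$\omega^{2p}=1$. On the unit circle the real part of this function is
$\cos(2p\theta)/(2p)$, with non-degenerate maxima at these roots. For small
$t>0$ the critical points move to $s_\omega=\omega+O(t^2)$. We deform the
circle slightly in the $C^2$ sense, keeping it symmetric about $\R$, so that it
passes through them. The $s_\omega$ are then the only local maxima of
$\Rea Q(\zeta)-\log|\zeta|$ on the contour, and they are non-degenerate.

We apply Cauchy's formula on this contour, and Lemma 4 with $w_0=0$ at each
$s_\omega$. The resulting functions $h_\omega$ satisfy
$$\Rea h_\omega(0)=\frac1{2p}-\frac{t^2\Rea\omega^2}{2p+2}+O(t^4),\qquad
h_\omega'(0)=\frac1{s_\omega}=\bar\omega+O(t^2).$$
Since $p\ge2$, there are non-real roots $\omega$, and for these
$\Rea h_\omega(0)>\Rea h_{\pm1}(0)$. The slopes $\Rea h'_\omega(0)$ for
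$\omega\in H$ are distinct. So there is a short closed interval $I$ to the right
of $0$ on which one pair $\omega,\bar\omega$ of non-real roots dominates all
other roots and the rest of the contour. Uniformly on $I$,
$$f_n^{(n)}(w)=\frac{2\,n!}{\sqrt n}\,
\Rea\Big((c(w)+o(1))\,e^{nh_n(w)}\Big),\qquad h_n\to h_\omega .$$
We may assume that $\Ima h_\omega'\ne0$ on $I$. Then $f_n^{(n)}$ changes sign on
$I$ at least $c_1n$ times for large $n$, with some $c_1>0$. By (\ref{ex}),
$\liminf N(f^{(n)})/n\le2p-1-c_1$. \hfill$\Box$

\vspace{.15in}
\noindent
{\bf Remark.} Theorem 2 has a consequence which needs no assumption on the
zeros: every transcendental real entire function of order $\rho\le\infty$
satisfies $\liminf N(f^{(n)})/n\ge\rho-2C-2$. This is trivial if $\rho\le2$, or
if $N(f^{(m)})=\infty$ for all $m$. Otherwise one applies Theorem 2, or
Langley's theorem \cite{L} if $\rho=\infty$, to a derivative $f^{(m)}$ with
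finitely many non-real zeros.

\end{document}
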